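\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fav}{Fav}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\di}{\,\mathrm d}

\begin{document}

\title{Menger Curvature and Thin Sets of Directions:\\
The Sharp Exponent in Besicovitch's Projection Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an Ahlfors regular set in the plane whose projections are large
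in a set of directions of measure $\delta$. The set of directions is
only assumed measurable. We show that a fixed portion of the set lies on
a curve of length $O(\delta^{-1-\varepsilon})$ and has Menger curvature
of at most this order. The exponent $1$ is optimal. Consequently the
analytic capacity of the set is at least a multiple of
$\delta^{1/2+\varepsilon}$, whereas the open half of Vitushkin's
conjecture predicts only a multiple of $\delta$. The proof is an
induction on the density of the set of directions. It combines
anisotropic rescaling with a rigidity property of nearly constant
projections.
\end{abstract}

\section{Introduction}

We bound the Menger curvature of a regular measure in terms of the size
of its set of good projection directions, with the optimal exponent.
Our main step is the construction of a short curve through all points
that have many good directions.

Throughout the introduction $\mu$ is a $1$-regular measure on $\RR^2$
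with compact support $E$. That is,
\[
C_\mu^{-1}r\le\mu(B(x,r))\le C_\mu r\qquad
\text{for all }x\in E,\ 0<r\le\diam E .
\]
If $c(x,y,z)$ is the inverse of the radius of the circle through three
points, the Menger curvature of a measure $\nu$ is
\[
c^2(\nu)=\iiint c(x,y,z)^2\di\nu(x)\di\nu(y)\di\nu(z).
\]
Lerman and Whitehouse~\cite{LW} extended this quantity to all dimensions
and bounded it by the Jones-type flatness of the measure. Their model was
the one-dimensional theory, in which curvature connects flatness with
the Cauchy integral and with the analytic capacity $\gamma$
\cite{Mel,MMV,Tol}. A basic question of that theory remains unanswered.
Let $P_\theta(x,y)=x\cos\theta+y\sin\theta$, and let $|\cdot|$ denote
Lebesgue measure. Is there an absolute $c>0$ such that every compact
planar set satisfies
\begin{equation}\label{eq:vit}
\gamma(E)\ge c\Fav(E),\qquad\text{where }\
\Fav(E)=\int_0^\pi|P_\theta E|\di\theta\,?
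\end{equation}
This is the quantitative form of the half of Vitushkin's conjecture that
was not disproved in~\cite{Mat,JM}; see~\cite{CT,CDD}.

Suppose that a set of unit diameter has projections of length comparable
to $1$ in a set of directions of measure $\delta$.
Then~\eqref{eq:vit} predicts $\gamma(E)\gtrsim\delta$. For a regular set
this follows if a fixed portion of $\mu$ has curvature
$O(\delta^{-2})$. We show that the correct exponent is $1$.

For a measure $\rho$ on $\RR$, let $\mathcal M\rho(u)$ be the supremum of
$\rho(U)/|U|$ over open intervals $U\ni u$. For $M_0\ge1$ and
$0<\delta\le\pi$, define the closed set
\[
F(M_0,\delta)=\Big\{x\in E:\
\big|\{\theta\in[0,\pi):\mathcal M(P_\theta\mu)(P_\theta x)\le M_0\}\big|
\ge\delta\Big\}.
\]
The good directions may depend on $x$ in an arbitrary way.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $C_1=C_1(C_\mu,M_0,\varepsilon)$ with
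the following property. If $0<\delta\le\pi$ and $B$ is a ball of radius
$r\le\diam E$, then $F(M_0,\delta)\cap B$ lies on a rectifiable curve of
length at most $C_1\delta^{-1-\varepsilon}r$, and
\[
c^2\big(\mu|_{F(M_0,\delta)\cap B}\big)\le C_1\delta^{-1-\varepsilon}r .
\]
\end{theorem}

If $P_\theta\mu$ has density at most $M_0$ for all $\theta$ in a set of
measure $\delta$, then $F(M_0,\delta)=E$. In that case the theorem is a
Carleson estimate for the curvature of $\mu$ itself, with constant
$O(\delta^{-1-\varepsilon})$. The next result assumes nothing about
projected densities.

\begin{theorem}\label{thm:cap}
Let $\kappa,\varepsilon>0$ and let $G\subset[0,\pi)$ be measurable with
$|G|=\delta>0$. Suppose that $|P_\theta E|\ge\kappa\diam E$ for all
$\theta\in G$. Then there is a rectifiable curve $\Gamma$ such that
\[
\mu(\Gamma)\ge c_1\diam E\quad\text{and}\quad
\HH(\Gamma)\le C_2\,\delta^{-1-\varepsilon}\diam E ,
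\]
where $c_1=c_1(C_\mu,\kappa)>0$ and $C_2=C_2(C_\mu,\kappa,\varepsilon)$.
Moreover,
\[
\gamma(E)\ge c_2\,\delta^{1/2+\varepsilon}\diam E ,
\qquad c_2=c_2(C_\mu,\kappa,\varepsilon)>0 .
\]
In particular, $\gamma(E)\ge c(C_\mu,\kappa)\int_G|P_\theta E|\di\theta$.
\end{theorem}

Theorem~\ref{thm:main} cannot be improved by any power of $\delta$.

\begin{proposition}\label{prop:sharp}
For $0<\delta\le1/10$ there is a $1$-regular measure $\mu$, with
$C_\mu$ and $\diam E$ comparable to $1$, such that $P_\theta\mu$ has
density at most $2$ for an arc of directions of length comparable to
$\delta$, while $c^2(\mu)\gtrsim\delta^{-1}$. Every curve containing $E$
has length $\gtrsim\delta^{-1}$. All the constants are absolute.
\end{proposition}

Quantitative forms of Besicovitch's theorem were obtained by
Tao~\cite{Tao}, and for arcs of directions by Martikainen and
Orponen~\cite{MO} and Orponen~\cite{Orp}. Chang and Tolsa~\cite{CT}
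bounded the analytic capacity of an arbitrary compact set from below
using $L^2$ projections over an arc, with a constant depending on the
arc. See also D\k{a}browski and Villa~\cite{DV}. The results closest to
ours are due to D\k{a}browski, who first treated measurable sets of
directions. He found big pieces of Lipschitz graphs in regular sets under
the hypothesis of bounded projected densities~\cite{Dab1}, and then under
the hypothesis of large Favard length~\cite{Dab2}. These papers do not
determine the optimal dependence on $\delta$.

For the $n$-th generation of the four-corner Cantor set, Marshall and
Uriarte-Tuero~\cite[Proposition~1.4]{MU} recently obtained the exponent
$1$ up to logarithms, following the work of Nazarov, Peres and
Volberg~\cite{NPV}. Their estimate is also linear in $1/\kappa$, and it
relies on the product structure of that set. We assume neither
self-similarity nor non-flatness at every scale.

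We do not prove~\eqref{eq:vit}, even for all regular sets. Our estimate
is sharp in the measure of the set of directions, but its dependence on
$M_0$ and $\kappa$ comes from compactness and is not explicit.
Remark~\ref{rem:M} locates this loss.

The proof rests on a comparison of two factors. Passing to an arc of
directions that is $K$ times shorter amounts to compressing the plane by
$K$ in one direction, and undoing the compression multiplies length by
$O(K)$. This is the loss. The gain comes from the places where $E$ ends.
At most such places a bounded projection is nearly constant, so the gap
must be filled by other parts of $E$. We show that this forces the
relevant directions, inside a suitable arc, to occupy a bounded number of
its $K$ subarcs. Their density then increases by a multiple of $K$, and
the factor $K^{-1-\varepsilon}$ supplied by the induction beats the loss.

Geometry adapted to an arc of directions also appears
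in~\cite{BV,Dab1,Dab2}. Our passage from constant projections to
polynomial moments is modeled on the classical proof of the support
theorem for the Radon transform~\cite{Str}.

\subsection{Organization of the Paper}
Section~\ref{sec:not} fixes notation, and Section~\ref{sec:curves}
collects what we need about curves. In Section~\ref{sec:red} we reduce
both theorems to three propositions, which are proved in
Sections~\ref{sec:corner}--\ref{sec:core}. Section~\ref{sec:sharp}
contains the example. Two covering arguments are placed in the appendix.

\section{Basic Notation and Definitions}\label{sec:not}

We fix $M\ge1$ and $a\in(1,2]$, and set $\tau=1/(200M)$. Constants $C,c$
and those implicit in $\lesssim$ may depend on $M$. Any further
dependence is displayed.

Points of the plane are written $z=(x,y)$. From now on we use the norm
$|z|=|x|+|y|$, and $B(z,r)$ is the corresponding closed ball. We put
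$\pi_t(z)=x+ty$, so that $|\pi_tz|\le|z|$ for $|t|\le1$. The image of a
measure $\nu$ under a map $f$ is denoted by $f\nu$.

A finite Borel measure $\sigma$ with compact support $E$ is
\emph{admissible} if
\begin{equation}\label{eq:low}
\sigma(B(z,r))\ge r\qquad\text{for all }z\in E,\ 0<r\le1 .
\end{equation}

\subsection{Windows}
A \emph{window} of generation $k\ge0$ is a dyadic subinterval
$J=[t_J,t_J+2^{-k}\tau)$ of $I_0=[0,\tau)$. We associate with it the map
\[
A_J(x,y)=(x+t_Jy,\,2^{-k}y),\qquad\text{for which}\qquad
\pi_s\circ A_J=\pi_{t_J+2^{-k}s}.
\]
Since $t_J+2^{-k}\le1$, we have $|A_Jz|\le|z|$. Hence $A_J\sigma$ is
admissible whenever $\sigma$ is.

The letter $K\ge2$ always denotes a power of two. The
\emph{$K$-children} of $J$ are the $K$ windows of length $|J|/K$ inside
it. A subset of $J$ is \emph{$(m,K)$-thin in $J$} if it meets at most $m$
of them.

\subsection{Squares and Their Good Directions}
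Given an admissible $\sigma$, let $\DD$ be the family of half-open dyadic
squares $Q$ that meet $E$ and have side $\ell(Q)\le1$. The center of $Q$
is $c_Q$. Let $G(Q)$ be the relatively closed set of $t\in I_0$ such that
\[
\pi_t\sigma(U)\le M|U|\quad\text{for every open interval }
U\supset[\pi_tc_Q-10\ell(Q),\,\pi_tc_Q+10\ell(Q)].
\]
Two properties follow at once:
\begin{align}
&\sigma\{z':|\pi_t(z'-z)|\le s\}\le2Ms
&&\text{if }t\in G(Q),\ z\in Q,\ s\ge11\ell(Q);\label{eq:strip}\\
&G(Q)\subset G(Q')
&&\text{if }\ell(Q')\ge2\ell(Q),\ |c_Q-c_{Q'}|\le5\ell(Q').\label{eq:mono}
\end{align}
For $\delta>0$ we set
\[
\TT(\delta)=\{Q\in\DD:|G(Q)|\ge\delta\tau\}.
\]
By~\eqref{eq:mono}, this family contains the ancestors in $\DD$ of each
of its members.

\subsection{Ends, Corners and Quiet Measures}
\begin{definition}
A square $Q\in\DD$ is an \emph{end} if it contains a point $z_Q\in E$
such that no point of $E$ at distance less than $\ell(Q)$ from $z_Q$ has
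a larger $x$-coordinate than $z_Q$. We fix one such point for each end.
\end{definition}

For an end $Q$, we define
$\sigma_Q(S)=\sigma(z_Q+\ell(Q)S)/\ell(Q)$. This measure
satisfies~\eqref{eq:low} for $r\le1/\ell(Q)$, and
\begin{equation}\label{eq:stripQ}
\sigma_Q\{|\pi_t|\le s\}\le2Ms\qquad\text{for }t\in G(Q),\ s\ge11 .
\end{equation}

\begin{definition}
Let $\Lambda\ge1$. An end $Q$ has a \emph{$\Lambda$-corner over} the
window $J$ if there are $z_1,z_2\in\supp\sigma_Q$ with
$|A_Jz_1|,|A_Jz_2|\le\Lambda$ and $|\det(A_Jz_1,A_Jz_2)|\ge1$.
\end{definition}

\begin{definition}
Let $0<\alpha\le1$. A measure $\rho$ on $\RR$ is \emph{$\alpha$-quiet on}
an interval $U$ if $|\int\psi\di\rho|\le\alpha$ for every $1$-Lipschitz
function $\psi$ supported in $U$ with $\int\psi=0$. It is
\emph{$\alpha$-quiet} if this holds for $U=[-1/\alpha,1/\alpha]$.
\end{definition}

The condition becomes stronger as $\alpha$ decreases. By the
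Arzel\`a--Ascoli theorem, if $\rho_n$ converges vaguely to a multiple of
Lebesgue measure, then $\rho_n$ is $\alpha$-quiet for all large $n$.

The quantity to be estimated is
\[
N(\delta)=\sup_{\sigma}\ \sup_{R\in\TT(\delta)}\ \frac1{\ell(R)}
\sum\big\{\ell(Q):Q\subset R,\ Q\in\TT(\delta),\ Q\text{ is an end}\big\},
\]
where $\sigma$ ranges over all admissible measures. We set $N(\delta)=0$
for $\delta>1$.

\section{Rectifiable Curves}\label{sec:curves}

\subsection{Known Results}
A compact connected set $\Gamma$ with $\HH(\Gamma)<\infty$ is the image of
a curve of length $O(\HH(\Gamma))$~\cite{DS}. For a dyadic square $Q$ of
any size, let
\[
\beta_\Gamma(Q)=\inf_{\text{lines }L}\ \sup_{z\in\Gamma\cap3Q}
\dist(z,L)/\ell(Q).
\]
Jones~\cite{Jones} proved that
\begin{equation}\label{eq:jones}
\sum_Q\beta_\Gamma(Q)^2\ell(Q)\le C\,\HH(\Gamma).
\end{equation}
Suppose that $\nu(B(z,r))\le r$ for all $z$ and $r$. If $\nu$ is supported
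on such a set $\Gamma$, then Jones's bound for curvature by
$\beta$-numbers~\cite[Theorem~31]{Pajot} and~\eqref{eq:jones} give
\begin{equation}\label{eq:curv}
c^2(\nu)\le C\,\HH(\Gamma).
\end{equation}
If $\nu\ne0$ has the same growth and is supported on a compact set $E$,
then Melnikov's inequality~\cite{Mel} states that
\begin{equation}\label{eq:mel}
\gamma(E)\ge c\,\nu(E)^{3/2}\big(\nu(E)+c^2(\nu)\big)^{-1/2}.
\end{equation}
The constants in these three inequalities are absolute.

\subsection{Ends Control Length}
For $R\in\DD$, let $\widehat R$ be the union of the $7\times7$ block of
dyadic squares of side $\ell(R)$ centered at $R$. Among the squares of
$\DD\setminus\TT(\delta)$ that lie in $\widehat R$ and have side at most
$\ell(R)$, let $\mathcal S(R,\delta)$ be the family of maximal ones. The
following two lemmas are proved in the appendix.

\begin{lemma}\label{lem:pack}
If $G(R)\neq\emptyset$, then
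$\sum_{S\in\mathcal S(R,\delta)}\ell(S)\le C_0\ell(R)$ for all
$\delta>0$, where $C_0=C_0(M)$.
\end{lemma}

\begin{lemma}\label{lem:curve}
Let $R\in\TT(\delta)$ and $0<\eta\le1$. There is a compact connected set
$\Gamma$ with
\[
\HH(\Gamma)\le C\big(N(\delta)+1/\eta\big)\ell(R)
\]
such that $\dist(z,\Gamma)\le\eta\,\ell(Q)$ whenever $Q\in\TT(\delta)$,
$Q\subset R$ and $z\in E\cap B(c_Q,3\ell(Q))$.
\end{lemma}

\section{Reduction of Theorems~\ref{thm:main} and~\ref{thm:cap}}
\label{sec:red}

Both theorems follow from the next estimate.

\begin{theorem}\label{thm:N}
There is $B=B(M,a)$ such that $N(\delta)\le B\delta^{-a}$ for all
$\delta>0$.
\end{theorem}

We derive it from three propositions, in which $\sigma$ is an arbitrary
admissible measure. The first gives the cost of shrinking a window.

\begin{proposition}\label{prop:corner}
Let $R\in\DD$, let $J'$ be a $K$-child of a window $J$, and let
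$0<\delta'\le1$. Let $\mathcal F$ be a family of ends $Q\subset R$, each
having a $\Lambda$-corner over $J$ and satisfying
$|G(Q)\cap J'|\ge\delta'|J'|$. Then
\[
\sum_{Q\in\mathcal F}\ell(Q)\le C(\Lambda)\,K\big(N(\delta')+K\big)\ell(R).
\]
\end{proposition}

The second says that a bounded projection is quiet at most ends.

\begin{proposition}\label{prop:quiet}
Let $R\in\DD$, $t\in G(R)$ and $0<\alpha\le1$. The ends $Q\subset R$ for
which $t\in G(Q)$ and $\pi_t\sigma_Q$ is not $\alpha$-quiet satisfy
$\sum\ell(Q)\le C(\alpha)\ell(R)$.
\end{proposition}

The third shows that the quiet directions at an end are thin. Its
essential feature is that $K$ is chosen after $\Lambda$ and $m$.

\begin{proposition}\label{prop:core}
There is $n_1=n_1(M)$ with the following property. Let
$(\Lambda,m)\mapsto K(\Lambda,m)$ be any function whose values are powers
of two. Then there are constants $\alpha>0$ and $\Lambda_*\ge1$, and a
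list of at most $n_1$ triples $(\Lambda_i,m_i,K_i)$ with
$K_i=K(\Lambda_i,m_i)$, all independent of $\sigma$, such that the
following holds. For each end $Q$ with $\Lambda_*\ell(Q)\le1$ there are a
family $\mathcal A(Q)$ of pairs $(J,i)$, where $J$ is a window, and sets
$Z(J,i)\subset J$ such that:
\begin{enumerate}
\item[(a)] if $t\in G(Q)$ and $\pi_t\sigma_Q$ is $\alpha$-quiet, then
$t\in Z(J,i)$ for some $(J,i)\in\mathcal A(Q)$;
\item[(b)] for $(J,i)\in\mathcal A(Q)$, the set $Z(J,i)$ is
$(m_i,K_i)$-thin in $J$;
\item[(c)] for $(J,i)\in\mathcal A(Q)$, the end $Q$ has a
$\Lambda_i$-corner over $J$;
\item[(d)] each $t\in G(Q)$ lies in $J$ for at most $n_1$ pairs
$(J,i)\in\mathcal A(Q)$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:N}}
Put $\eta=1/(4n_1+8)$. We apply Proposition~\ref{prop:core} with a
function $K(\Lambda,m)$ that will be specified in Step~3. For now we
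require only that
\begin{equation}\label{eq:L}
L_i:=\eta^2K_i/m_i\ge2/\eta^2 .
\end{equation}
We also take $B\ge\max_iK_i$.

Let $0<\delta\le1$ and assume that $N(\delta')\le B\delta'^{-a}$ for all
$\delta'\ge2\delta$. Our first goal is to show that, for
$R\in\TT(\delta)\setminus\TT(2\delta)$,
\begin{equation}\label{eq:onetree}
\sum\big\{\ell(Q):Q\subset R,\ Q\in\TT(\delta),\ Q\text{ is an end}\big\}
\le\Big(C'+\frac{B\delta^{-a}}{4C_0}\Big)\ell(R),
\end{equation}
where $C'$ is independent of $B$ and $\delta$. Squares with
$\Lambda_*\ell(Q)>1$ contribute at most $C(\Lambda_*)\ell(R)$. Let
$\mathcal E$ be the family of the remaining ends in the sum. Write
\[
G=G(R),\qquad d(J)=|G\cap J|/|J| .
\]
For $Q\in\mathcal E$ we have $G(Q)\subset G$ and $|G(Q)|\ge|G|/2$.

\medskip\noindent\emph{Step 1: discarding directions.}
Fix $Q\in\mathcal E$. Remove from $G(Q)$ every point that lies in a
window of one of these kinds:
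\begin{enumerate}
\item[(i)] a window $J$ with $d(J)<\eta\delta$;
\item[(ii)] a window $J$ with $|G(Q)\cap J|<\eta|G\cap J|$;
\item[(iii)] a $K_i$-child $J'$ of $J$, where $(J,i)\in\mathcal A(Q)$,
such that $J'$ meets $Z(J,i)$ and
$|G(Q)\cap J'|<\eta|G(Q)\cap J|/m_i$.
\end{enumerate}
By considering maximal windows, we see that (i) and (ii) each remove
measure at most $\eta|G|$. By (b) and (d), (iii) removes at most
\[
\eta\sum_{(J,i)\in\mathcal A(Q)}|G(Q)\cap J|\le\eta n_1|G| .
\]
Thus a set of measure at least $|G|/4$ survives.

Suppose that $t$ survives and that $\pi_t\sigma_Q$ is $\alpha$-quiet.
Choose $(J,i)$ as in (a), and let $J'$ be the $K_i$-child of $J$
containing $t$. Since $t$ was not removed,
\[
d(J')\ge\frac{|G(Q)\cap J'|}{|J'|}
\ge\frac{\eta K_i}{m_i}\,\frac{|G(Q)\cap J|}{|J|}\ge L_i\,d(J)
\ge L_i\eta\delta ,
\]
and also $|G(Q)\cap J'|\ge\eta\,d(J')|J'|$.

Let $\mathcal J_i$ be the family of all windows $J'$ that are
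$K_i$-children of a window $J$ with $d(J')\ge L_id(J)\ge L_i\eta\delta$.
This family does not depend on $Q$. We sum $\ell(Q)$ times the surviving
measure over $\mathcal E$. Proposition~\ref{prop:quiet} handles the
directions that are not quiet. Property (c) and
Proposition~\ref{prop:corner} handle the others. We obtain
\begin{equation}\label{eq:sum}
\frac{|G|}{4\ell(R)}\sum_{Q\in\mathcal E}\ell(Q)\le C(\alpha)|G|
+\sum_iC(\Lambda_i)K_i\sum_{J'\in\mathcal J_i}|G\cap J'|\,
\big(N(\eta d(J'))+K_i\big).
\end{equation}
By~\eqref{eq:L}, $2\delta\le\eta d(J')\le1$ for $J'\in\mathcal J_i$. The
last factor in~\eqref{eq:sum} is therefore at most
$2B(\eta d(J'))^{-a}$.

\medskip\noindent\emph{Step 2: counting windows.}
This is an upcrossing estimate. We claim that for every integer $l$,
\begin{equation}\label{eq:up}
\sum\big\{|G\cap J'|:J'\in\mathcal J_i,\ 2^l\le d(J')<2^{l+1}\big\}
\le2|G|\log_2K_i .
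\end{equation}
Consider only the windows in this sum whose generation lies in one
residue class modulo $\log_2K_i$, and let $J_1'$ be one of them. Any
other one, $J_2'\subsetneq J_1'$, is a $K_i$-child of a window
$J_2\subset J_1'$ with $d(J_2)<2^{l+1}/L_i\le2^{l-1}$. The union of these
windows $J_2$ meets $G$ in measure at most
$2^{l-1}|J_1'|\le|G\cap J_1'|/2$. Each successive layer of nested windows
thus contributes at most half as much as the preceding layer, which
proves~\eqref{eq:up}.

\medskip\noindent\emph{Step 3: choosing $K$.}
Only those $l$ with $2^{l+1}>L_i\eta\delta$ occur. Summing a geometric
series in~\eqref{eq:sum} gives
\[
\frac1{\ell(R)}\sum_{Q\in\mathcal E}\ell(Q)\le4C(\alpha)
+B\delta^{-a}\sum_i\widetilde C(\Lambda_i)\,m_i^a\,K_i^{1-a}\log_2K_i ,
\]
where $\widetilde C(\Lambda)$ depends only on $\Lambda$ and $M$. Since
$a>1$, we can define $K(\Lambda,m)$ so large that~\eqref{eq:L} holds and
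\[
\widetilde C(\Lambda)\,m^aK^{1-a}\log_2K\le\frac1{4C_0n_1}.
\]
This proves~\eqref{eq:onetree}.

\medskip\noindent\emph{Step 4: closing the induction.}
The induction hypothesis also yields~\eqref{eq:onetree} with $2^j\delta$
in place of $\delta$, for every $j\ge0$ with $2^j\delta\le1$. Let
$R_0\in\TT(\delta)$. An end $Q\subset R_0$ in $\TT(\delta)$ belongs to
$\TT(2^j\delta)\setminus\TT(2^{j+1}\delta)$ for one such $j$. It is then
contained in a square $R\in\mathcal S(R_0,2^{j+1}\delta)$, and
$R\in\TT(2^j\delta)$. By Lemma~\ref{lem:pack},
\[
N(\delta)\le C_0\sum_{j\ge0,\ 2^j\delta\le1}
\Big(C'+\frac{B(2^j\delta)^{-a}}{4C_0}\Big)
\le\Big(2C_0C'+\frac B2\Big)\delta^{-a}.
\]
If $B\ge4C_0C'$, the right side is at most $B\delta^{-a}$. The required
bound is trivial for $\delta>1$. It now follows for $\delta>2^{-h}$ by
induction on $h$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Normalize $\diam E=1$. The measure $\sigma=2C_\mu\mu$ and all its
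rotations are admissible. Take $M=2C_\mu M_0$ and
$a=1+\min(\varepsilon,1)$.

Cover $[0,\pi)$ by $O(M)$ arcs of length $\arctan\tau$. Each point of
$F(M_0,\delta)$ has a set of good directions of measure at least
$c\delta$ in one of these arcs. We treat the arcs separately, and rotate
so that the arc in question is $[0,\arctan\tau)$.

With $t=\tan\theta$ we have $P_\theta=\cos\theta\cdot\pi_t$. If $\theta$
is good for $z$, then $\pi_t\sigma(U)\le M|U|$ for every open interval
$U\ni\pi_tz$. Hence every square of $\DD$ containing one of the points
under consideration belongs to $\TT(c\delta)$.

The ball $B$ meets $O(1)$ dyadic squares $R$ of a fixed side, comparable
to $r$ and at most $1$. Apply Lemma~\ref{lem:curve} with $\eta=1$ to
those that belong to $\TT(c\delta)$. Letting $\ell(Q)\to0$, we see that
the resulting sets contain all our points in $B$. By
Theorem~\ref{thm:N} they have length at most $C(a)\delta^{-a}r$.
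Joining the sets obtained from all the squares and all the arcs by
segments gives the curve. The curvature estimate follows
from~\eqref{eq:curv}.\qed

\subsection{Proof of Theorem~\ref{thm:cap}}
Normalize $\diam E=1$, so that $\mu(E)\le C_\mu$. By the weak type
inequality for $\mathcal M$, there is $M_0=M_0(C_\mu,\kappa)$ such that
$|\{\mathcal M(P_\theta\mu)>M_0\}|\le\kappa/2$ for all $\theta$. For
$\theta\in G$, the set
\[
X_\theta=P_\theta E\cap\{\mathcal M(P_\theta\mu)\le M_0\}
\]
therefore has measure at least $\kappa/2$. The lower density of
$P_\theta\mu$ is at least $1/(2C_\mu)$ at each point of $P_\theta E$, so
$\mu(P_\theta^{-1}X_\theta)\ge\kappa/(4C_\mu)$.

By Fubini's theorem there are $c_1,c>0$, depending only on $C_\mu$ and
$\kappa$, such that $F=F(M_0,c\delta)$ has $\mu(F)\ge c_1$.
Theorem~\ref{thm:main} provides $\Gamma$ and bounds $c^2(\mu|_F)$ by a
multiple of $\delta^{-1-\varepsilon}$. The capacity estimate follows by
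applying~\eqref{eq:mel} to a constant multiple of $\mu|_F$. For the last
assertion take $\varepsilon=1/2$ and use $|P_\theta E|\le1$.\qed

\section{Proof of Proposition~\ref{prop:corner} via Anisotropic Rescaling}
\label{sec:corner}

Let $\lambda$ be the power of two in $[4\Lambda,8\Lambda)$. Squares with
$\lambda\ell(Q)>\ell(R)$ contribute at most $C(\Lambda)\ell(R)$, and we
discard them. Put $\sigma'=A_{J'}\sigma$, and let $\TT'$ denote the
family $\TT(\delta')$ associated with $\sigma'$.

For $Q\in\mathcal F$, let $Q'$ be the dyadic square of side
$\lambda\ell(Q)$ containing $A_{J'}z_Q$. Suppose that
$t\in G(Q)\cap J'$ and that $s\in I_0$ satisfies
$\pi_s\circ A_{J'}=\pi_t$. Then
\[
|\pi_sc_{Q'}-\pi_tc_Q|\le(\lambda+1)\ell(Q)\le10\ell(Q')-10\ell(Q).
\]
So $s$ is a good direction for $Q'$ with respect to $\sigma'$. It follows
that $Q'\in\TT'$.

Since $A_{J'}$ is a contraction, the squares $Q'$ lie in a bounded number
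of dyadic squares of side $\ell(R)$. It suffices to consider one of
these, $R'$, which belongs to $\TT'$. Apply Lemma~\ref{lem:curve} to
$\sigma'$ and $R'$, with a value of $\eta$ to be chosen, and call the
resulting set $\Gamma$.

We can write $A_{J'}=A\circ A_J$, where $A(x,y)=(x+s_0y,\,y/K)$ for some
$s_0\in I_0$. The map $A$ is a contraction and $\|A^{-1}\|\le2K$. Set
$\widetilde\Gamma=A^{-1}\Gamma$.

The corner of $Q$ consists of $z_Q$ and two further points of $E$. Their
images under $A_{J'}$ lie in $B(c_{Q'},3\ell(Q'))$, and hence within
$\eta\lambda\ell(Q)$ of $\Gamma$. Their images under $A_J$ are therefore
within $2K\eta\lambda\ell(Q)$ of $\widetilde\Gamma$. These last three
images span a triangle with diameter at most $2\Lambda\ell(Q)$ and area
at least $\ell(Q)^2/2$.

Let $Q''$ be the dyadic square of side $\lambda\ell(Q)$ containing
$A_Jz_Q$. If $\eta=c(\Lambda)/K$ with $c(\Lambda)$ sufficiently small,
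then $\widetilde\Gamma\cap3Q''$ contains three points spanning area at
least $\ell(Q)^2/4$. Thus $\beta_{\widetilde\Gamma}(Q'')\ge c'(\Lambda)>0$.

The map $Q\mapsto Q''$ has multiplicity at most $C(\Lambda)$. To see
this, fix $Q$ and $t\in G(Q)\cap J'$. Any $\widetilde Q\in\mathcal F$
with $\widetilde Q''=Q''$ has side $\ell(Q)$ and satisfies
$|\pi_t(z_{\widetilde Q}-z_Q)|\le2\lambda\ell(Q)$. The balls
$B(z_{\widetilde Q},\ell(Q))$ have bounded overlap, and each has mass at
least $\ell(Q)$. By~\eqref{eq:strip} their union has mass
$\lesssim\lambda\ell(Q)$.

Now~\eqref{eq:jones} bounds the sum of $\ell(Q)$, over the squares with
$Q'\subset R'$, by
\[
C(\Lambda)\HH(\widetilde\Gamma)\le C(\Lambda)K\,\HH(\Gamma)
\le C(\Lambda)K\big(N(\delta')+K\big)\ell(R).\qquad\qed
\]

\section{Proof of Proposition~\ref{prop:quiet}}\label{sec:quiet}

Let $\rho$ be the restriction of $\pi_t\sigma$ to the interval with
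center $\pi_tc_R$ and half-length $11\ell(R)/\alpha$. Then
$\rho(\RR)\le22M\ell(R)/\alpha$. Let $h(u,s)$, $s>0$, be the Poisson
integral of $\rho$. Green's formula, applied to $h-\log(1+h)$ on the
half-planes $\{s>s_0\}$ with $s_0\to0$, gives
\begin{equation}\label{eq:green}
\iint\frac{|\nabla h|^2}{(1+h)^2}\,s\di u\di s\le\rho(\RR).
\end{equation}

Consider now the measures $\rho'$ on $\RR$ with $\rho'[-s,s]\le2Ms$ for
all $s\ge11$. Their Poisson integrals $h'$ are bounded by $C$ on the box
$W=[-1,1]\times[1,2]$. We claim that
\[
\iint_W|\nabla h'|^2\ge c(\alpha)>0
\qquad\text{if $\rho'$ is not $\alpha$-quiet.}
\]
Otherwise there is a sequence of such measures, none of them
$\alpha$-quiet, for which the integrals tend to zero. A subsequence
converges vaguely, and the growth bound makes its Poisson integrals
converge locally uniformly. The limiting harmonic function is constant on
$W$, hence everywhere. So the limiting measure is a multiple of Lebesgue
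measure, which is a contradiction.

Let $Q$ be one of the ends in the proposition, and rescale $\rho$ about
$\pi_tz_Q$ by the factor $\ell(Q)$. The result has the above growth
by~\eqref{eq:strip}, and it agrees with $\pi_t\sigma_Q$ on
$[-1/\alpha,1/\alpha]$. Consequently the box
$(\pi_tz_Q,0)+\ell(Q)W$ contributes at least $c'(\alpha)\ell(Q)$ to the
left side of~\eqref{eq:green}. These boxes have bounded overlap,
by~\eqref{eq:low} and~\eqref{eq:strip}. Summing over $Q$ proves the
proposition.\qed

\section{Proof of Proposition~\ref{prop:core} via Rigidity of Quiet
Projections}\label{sec:core}

We fix a continuous function $\chi:\RR\to[0,1]$ that equals $1$ on
$[-1,1]$ and vanishes outside $(-2,2)$. We write $\chi(y)\nu$ for the
measure $\nu$ weighted by $\chi$ of the second coordinate. The plan is to
remove mass from $\sigma_Q$ one dyadic height at a time, starting with
the largest. If a removal spoils quietness, the direction belongs to a
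thin set. If no removal does, the end itself confines the direction to a
thin set.

\subsection{Polynomial Moments}

\begin{lemma}\label{lem:mom}
Let $\nu_n$ be measures supported in a fixed horizontal strip and
converging vaguely to $\nu$. Let $U$ be an open interval, possibly $\RR$.
Suppose that $T_n\subset I_0$ is not $(2n,K_n)$-thin in $I_0$, and that
for every $\varphi\in C_c^\infty(U)$,
\[
K_n^n\sup_{t\in T_n}\Big|\int\varphi'\circ\pi_t\di\nu_n\Big|
\longrightarrow0 .
\]
Then, along a subsequence, there are $t_n\in T_n$ converging to some
$t_*$ with the following property. For each $j\ge0$, the measure
$\pi_{t_*}(y^j\nu)$ has on $U$ a polynomial density of degree at most
$j$.
\end{lemma}

\begin{proof}
The set $T_n$ contains $n$ points at mutual distances at least
$\tau/K_n$. At least $\sqrt n$ of them lie in one interval of length
$\tau/\lfloor\sqrt n\rfloor$. Let $t_n$ be one of these, and pass to a
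subsequence with $t_n\to t_*$.

Fix $\varphi$ and $j$, and put $g_n(t)=\int\varphi'\circ\pi_t\di\nu_n$.
The $j$-th divided difference of $g_n$ at $j+1$ of the selected points is
at most $C(j)K_n^j\sup_{T_n}|g_n|$, so it tends to zero. It equals
$g_n^{(j)}(s_n)/j!$ for some $s_n\to t_*$. Since
$g_n^{(j)}(t)=\int y^j\,\varphi^{(j+1)}\circ\pi_t\di\nu_n$, we obtain
\[
\int y^j\,\varphi^{(j+1)}\circ\pi_{t_*}\di\nu=0 .
\]
Thus the derivative of order $j+1$ of $\pi_{t_*}(y^j\nu)$ vanishes on
$U$.
\end{proof}

\subsection{Removing One Height}

\begin{lemma}\label{lem:far}
For each $\alpha'\in(0,1]$ there is $m$ such that, for every $K$, there
is $\alpha\in(0,\alpha']$ with the following property. Suppose that
$\nu\{|x|\le s,\ |y|\le2\}\le4Ms$ for all $s\ge11$. Then
\[
\big\{t\in I_0:\ \pi_t(\chi(y)\nu)\text{ is $\alpha$-quiet and }
\pi_t(\chi(2y)\nu)\text{ is not $\alpha'$-quiet}\big\}
\]
is $(m,K)$-thin in $I_0$.
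\end{lemma}

\begin{proof}
If not, then for every $n$ there is $K_n$ for which the conclusion fails
with $m=2n$ and $\alpha=\alpha'K_n^{-n}/n$. Let $\nu_n$ be a
counterexample, and let $T_n$ be the corresponding set of directions.
Along a subsequence, $\chi(y)\nu_n$ converges vaguely to a measure
$\omega$.

Apply Lemma~\ref{lem:mom} with $U=\RR$. The density $p_0$ of
$\pi_{t_*}\omega$ is constant. The polynomial density of
$\pi_{t_*}(y^j\omega)$ is bounded on $\RR$ by $2^jp_0$, so it is constant
as well. Approximating $\chi(2y)$ uniformly on $[-2,2]$ by polynomials,
we find that $\pi_{t_*}(\chi(2y)\omega)$ is a multiple of Lebesgue
measure.

Since $\chi(2y)\chi(y)=\chi(2y)$, this multiple is the vague limit of
$\pi_{t_n}(\chi(2y)\nu_n)$. These measures are then $\alpha'$-quiet for
large $n$, contrary to $t_n\in T_n$.
\end{proof}

\subsection{Quiet Directions at an End}

\begin{lemma}\label{lem:near}
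For each $H\ge1$ there is $m$ such that, for every $K$, there is
$\alpha>0$ with the following property. Let $\nu$ be an admissible
measure whose support contains $0$ and misses $\{|z|<1,\ x>0\}$. Then the
set of $t\in I_0$ satisfying the three conditions below is $(m,K)$-thin
in $I_0$:
\begin{enumerate}
\item[(i)] $\nu\{|\pi_t|\le s\}\le2Ms$ for all $s\ge11$;
\item[(ii)] $\supp\nu$ misses $\{|\pi_t|\le11,\ H\le|y|\le3H\}$;
\item[(iii)] $\pi_t(\chi(y/H)\nu)$ is $\alpha$-quiet on $[-1,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
As before, assume that there are counterexamples $\nu_n$ with $m=2n$,
$K=K_n$ and $\alpha=K_n^{-n}/n$. By (i) we may suppose that
$\nu_n\to\nu$ vaguely. The limit satisfies~\eqref{eq:low}, and its
support contains $0$ and misses $\{|z|<1,\ x>0\}$.

Apply Lemma~\ref{lem:mom} to $\chi(y/H)\nu_n$ with $U=(-1,1)$. We use the
coordinates $(u,y)$, where $u=\pi_{t_*}z$. By (ii), $\nu$ has no mass in
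$\{|u|<1,\ H<|y|<3H\}$. So $\nu$ agrees with $\chi(y/H)\nu$ on
\[
V=\{|u|<1,\ |y|<3H\}.
\]
The projection of $\nu|_V$ onto the $u$-axis has a constant density
$p_0$, and $p_0\le11M$ by (i).

Disintegrate $\nu|_V=\int\omega_u\di u$, where each $\omega_u$ is a
measure of mass $p_0$ on $[-H,H]$. All the moments of $\omega_u$ agree
almost everywhere with polynomials in $u$. We may therefore define
$\omega_u$ for every $u\in(-1,1)$ so that $u\mapsto\omega_u$ is weakly
continuous.

Let $E'=V\cap\supp\nu$. If $y\in\supp\omega_u$, then $(u,y)\in E'$ by
weak continuity. Conversely, let $(u,y)\in E'$. For small $r<b$,
inequality~\eqref{eq:low} gives
\[
r\le\int_{u-r}^{u+r}\omega_v[y-b,y+b]\di v .
\]
Letting first $r$ and then $b$ tend to zero, we get
$\omega_u\{y\}\ge1/2$. Hence the slice of $E'$ at $u$ is finite and
equals $\supp\omega_u$.

Choose $b\in(0,1)$ such that $0$ is the only atom of $\omega_0$ in
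$[-b,b]$. For $u$ near $0$, the measure $\omega_u$ has an atom in
$(-b,b)$ and none at $\pm b$. Let $f(u)$ be its largest atom in
$(-b,b)$. The function $f$ is upper semicontinuous because $E'$ is closed
in $V$. It is lower semicontinuous by weak continuity. So $E'$ contains
the graph of a continuous function with $f(0)=0$.

For small $s>0$, the graph over $[0,s]$ contains at least $|f(s)|/(3s)$
points whose heights are $3s$ apart. The balls of radius $s$ about these
points are disjoint, and they lie in $V\cap\{|u|\le2s\}$. Therefore
$|f(s)|/3\le4p_0s$, which gives $|f(s)|\le132Ms$. The point of $E'$ with
coordinates $(u,y)=(s,f(s))$ thus has
\[
x=s-t_*f(s)\ge(1-132M\tau)s>0 .
\]
Its norm is less than $1$ when $s$ is small. This is a contradiction.
\end{proof}

\subsection{Occupied Heights}
Let $Q$ be an end. For $k\ge0$ put
\[
S_k(t)=\pi_t\big(\chi(2^{-k}y)\sigma_Q\big).
\]
We say that $k\ge1$ is \emph{$\Lambda$-occupied at $t$} if
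$\supp\sigma_Q$ contains a point with $|\pi_tz|\le\Lambda$ and
$2^{k-1}\le|y|\le2^{k+1}$. If $k$ is not $\Lambda$-occupied at $t$, then
$S_k(t)=S_{k-1}(t)$ on $[-\Lambda,\Lambda]$. Set $n=\lceil12M\rceil$.

\begin{lemma}\label{lem:occ}
Let $t\in G(Q)$ and $11\le\Lambda\le1/\ell(Q)$. At most $n$ integers $k$
with $2^k>\Lambda$ are $\Lambda$-occupied at $t$.
\end{lemma}

\begin{proof}
Choose a point for each such $k$ in a fixed residue class modulo $3$. The
heights of these points differ by more than $2\Lambda$. The balls of
radius $\Lambda$ about them are therefore disjoint. Each has
$\sigma_Q$-mass at least $\Lambda$ and lies in $\{|\pi_t|\le2\Lambda\}$.
By~\eqref{eq:stripQ} there are at most $4M$ of them.
\end{proof}

\subsection{Concluding the Proof of Proposition~\ref{prop:core}}

\noindent\emph{The constants.}
We take $n_1=n(n+1)^2$ and index the triples by $i=(j,l)$, where
$0\le j,l\le n$. Start with $k_0=4$. Given $k_j$, we make the following
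choices in order.
\begin{enumerate}
\item Put $H_j=2^{k_j}$ and $\Lambda_{j,0}=23M+3H_j$. Let $m_{j,0}$ be
given by Lemma~\ref{lem:near} with $H=H_j$, and set
$K_{j,0}=K(\Lambda_{j,0},m_{j,0})$. Let $\alpha_{j,0}$ be the
corresponding accuracy, decreased if necessary so that
$\alpha_{j,0}\le\tau^2/200$.
\item For $l=1,\dots,n$, put $\Lambda_{j,l}=23M+1/\alpha_{j,l-1}$. Let
$m_{j,l}$ be given by Lemma~\ref{lem:far} with
$\alpha'=\alpha_{j,l-1}$, and set $K_{j,l}=K(\Lambda_{j,l},m_{j,l})$. Let
$\alpha_{j,l}\le\alpha_{j,l-1}$ be the corresponding accuracy.
\item Choose $k_{j+1}\ge k_j+2$ with $2^{k_{j+1}}\ge23M/\alpha_{j,n}$.
\end{enumerate}
Finally, set $\alpha=\min_j\alpha_{j,n}$ and $\Lambda_*=2^{k_{n+1}}$.

\medskip\noindent\emph{The sets.}
Fix an end $Q$ with $\Lambda_*\ell(Q)\le1$. Let $Z(I_0,(j,0))$ consist of
the $t\in G(Q)$ that satisfy (ii) and (iii) of Lemma~\ref{lem:near} for
$\nu=\sigma_Q$, $H=H_j$ and accuracy $\alpha_{j,0}$. For $l\ge1$ and a
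window $J$ of generation $k>k_{j+1}$, let
\[
Z(J,(j,l))=\big\{t\in G(Q)\cap J:\ S_k(t)\text{ is $\alpha_{j,l}$-quiet, }
S_{k-1}(t)\text{ is not $\alpha_{j,l-1}$-quiet}\big\}.
\]
Let $\mathcal A(Q)$ be the family of those pairs for which the set just
defined is nonempty.

\medskip\noindent\emph{Proof of (a).}
Let $t\in G(Q)$ and suppose that $\pi_t\sigma_Q$ is $\alpha$-quiet. By
Lemma~\ref{lem:occ}, one of the $n+1$ ranges $(k_j,k_{j+1}]$ contains no
integer that is $11$-occupied at $t$. Fix this $j$. Condition (ii) of
Lemma~\ref{lem:near} then holds with $H=H_j$, and
$S_{k_j}(t)=S_{k_{j+1}}(t)$ on $[-11,11]$.

Let $q(k)$ be the largest $l\in\{0,\dots,n\}$ for which $S_k(t)$ is
$\alpha_{j,l}$-quiet, with $q(k)=-1$ if there is no such $l$. As
$\sigma_Q$ has compact support, $q(k)=n$ for large $k$. If
$q(k_{j+1})\ge0$, then $t\in Z(I_0,(j,0))$.

Suppose instead that $q(k_{j+1})=-1$. We have $q(k-1)=q(k)$ unless $k$ is
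$(1/\alpha_{j,n})$-occupied at $t$. By Lemma~\ref{lem:occ} this happens
for at most $n$ integers $k>k_{j+1}$. The total decrease of $q$ is $n+1$,
so some $k>k_{j+1}$ satisfies $q(k-1)\le q(k)-2$. Then $l=q(k)\ge1$, and
$t\in Z(J,(j,l))$ for the window $J\ni t$ of generation $k$.

\medskip\noindent\emph{Proof of (b).}
For $l=0$ this is Lemma~\ref{lem:near}. For $l\ge1$, let $J$ have
generation $k$ and put $\nu=A_J\sigma_Q$. Since $J$ meets $G(Q)$, the
growth hypothesis of Lemma~\ref{lem:far} follows from~\eqref{eq:stripQ}.
Moreover, for $t=t_J+2^{-k}s$,
\[
S_k(t)=\pi_s(\chi(y)\nu),\qquad S_{k-1}(t)=\pi_s(\chi(2y)\nu).
\]
So Lemma~\ref{lem:far} gives the required thinness.

\medskip\noindent\emph{Proof of (c).}
Take $t\in Z(J,(j,l))$. The ball $B(0,23M)$ has $\sigma_Q$-mass at least
$23M$, while the strip $\{|\pi_t|\le11\}$ has mass at most $22M$. Hence
there is $z_2\in\supp\sigma_Q$ with $|z_2|\le23M$ and $|\pi_tz_2|>11$.
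For any point $z_1=(x_1,y_1)$, computing the determinant in the
coordinates $(\pi_t,y)$ gives
\begin{equation}\label{eq:det}
|\det(z_1,z_2)|\ge11|y_1|-23M|\pi_tz_1| .
\end{equation}

Suppose first that $l=0$, so that $A_J$ is the identity. Put $s=\tau/12$
and $\varphi(u)=(2s-|u|)_+$. By~\eqref{eq:low},
\[
\int\varphi\di S_{k_j}(t)\ge s^2>\alpha_{j,0}.
\]
Testing quietness with $\varphi-\varphi(\cdot-4s)$ shows that
$S_{k_j}(t)$ has mass in $(2s,6s)$. So there is $z_1\in\supp\sigma_Q$
with $2s<\pi_tz_1<6s$ and $|y_1|<H_j$.

If $x_1\le0$, then $\pi_tz_1\le\tau|y_1|$. If $x_1>0$, then $|z_1|\ge1$
because $Q$ is an end. This forces $|y_1|\ge1/2$, and again
$\pi_tz_1\le\tau|y_1|$. In both cases $|y_1|\ge1/6$,
and~\eqref{eq:det} gives
\[
|\det(z_1,z_2)|\ge(11-23M\tau)/6\ge1 .
\]
Both points have norm at most $\Lambda_{j,0}$.

Now suppose that $l\ge1$. Write $\alpha'=\alpha_{j,l-1}$, and let $k$ be
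the generation of $J$. The measure $S_k(t)$ is $\alpha'$-quiet and
$S_{k-1}(t)$ is not. So there is $z_1\in\supp\sigma_Q$ with
\begin{equation}\label{eq:mate}
|\pi_tz_1|\le1/\alpha',\qquad2^{k-1}\le|y_1|\le2^{k+1}.
\end{equation}
Then $|A_Jz_1|\le1/\alpha'+3\le\Lambda_{j,l}$, and
$|A_Jz_2|\le23M\le\Lambda_{j,l}$. Since $\det A_J=2^{-k}$ and
$2^k\ge23M/\alpha'$, inequality~\eqref{eq:det} gives
$|\det(A_Jz_1,A_Jz_2)|\ge9/2$.

\medskip\noindent\emph{Proof of (d).}
Fix $t'\in G(Q)$. For each index $(j,0)$ there is only one window. Let
$l\ge1$, and suppose that $t'\in J$ with $(J,(j,l))\in\mathcal A(Q)$. The
point in~\eqref{eq:mate} satisfies
$|\pi_{t'}z_1|\le1/\alpha'+2\tau\le2/\alpha'$. The generation of $J$ is
thus $(2/\alpha')$-occupied at $t'$. By Lemma~\ref{lem:occ} there are at
most $n$ such windows for each of the indices $(j,l)$. This completes the
proof.\qed

\begin{remark}\label{rem:M}
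Lemma~\ref{lem:occ} bounds the number of heights that can take part in
filling a gap. This bound is independent of how far apart the heights
are, which is why no structure of the set of directions is needed. Each
height costs one use of compactness, however, and there may be about $M$
of them. A proof of~\eqref{eq:vit} along these lines would have to treat
all the heights together.
\end{remark}

\section{Proof of Proposition~\ref{prop:sharp}}\label{sec:sharp}

Put $\rho=(1-\delta)/3$ and $n=\lfloor1/\delta\rfloor$. Consider the maps
$f_i(z)=\rho z+b_i$, where
\[
b_0=(0,0),\qquad b_1=(1/3,1/2),\qquad b_2=(2/3,0).
\]
Let $E_0=[0,1]\times\{0\}$ and $E_{j+1}=\bigcup_if_i(E_j)$. We take
$E=E_n$ and $\mu=\HH|_E$.

The maps $f_i$ send $U=[0,1]\times[0,3/4]$ to subrectangles at mutual
distances at least $1/4$. For $0\le j\le n$, each of the $3^j$ rectangles
of generation $j$ has mass $(1-\delta)^{n-j}\rho^j$, which lies between
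$\rho^j/3$ and $\rho^j$. Hence $\mu$ is $1$-regular with an absolute
constant.

For $|t|\le\delta/10$ we have
\[
\pi_tf_i(U)\subset
\big[\,i/3-|t|,\ (i+1)/3-\delta/3+|t|\,\big],
\]
and these three intervals are disjoint. By induction, $\pi_t$ is
injective on $E$. It preserves the length of horizontal segments, so
$\pi_t\mu$ has density at most $1$. Thus $P_\theta\mu$ has density at
most $2$ whenever $|\tan\theta|\le\delta/10$.

Take a rectangle of generation $j<n$ and one point in each of its three
children. The triangle they form has curvature $\gtrsim\rho^{-j}$. These
triples contribute $\gtrsim3^j\rho^{3j}\rho^{-2j}\gtrsim1$ to $c^2(\mu)$,
and different generations give disjoint sets of triples. Therefore
$c^2(\mu)\gtrsim n\gtrsim\delta^{-1}$. The assertion about curves follows
from~\eqref{eq:curv}.\qed

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:pack}}
For each $S\in\mathcal S(R,\delta)$, choose a point $w_S\in E\cap S$ and
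put $B_S=B(w_S,\ell(S))$. Suppose that $B_S$ meets $B_{S'}$ and that
$\ell(S')\le\ell(S)/4$. The parent $P$ of $S'$ belongs to $\TT(\delta)$
by maximality. It satisfies $2\ell(P)\le\ell(S)$ and
$|c_P-c_S|\le3\ell(S)$. Then~\eqref{eq:mono} gives $S\in\TT(\delta)$,
which is false.

Intersecting balls therefore have comparable radii, so the balls $B_S$
have bounded overlap. They lie in $B(c_R,10\ell(R))$, whose mass is at
most $20M\ell(R)$ because $G(R)\ne\emptyset$. The lemma follows
from~\eqref{eq:low}.\qed

\subsection{Proof of Lemma~\ref{lem:curve}}
Write $\mathcal S=\mathcal S(R,\delta)$ and
\[
Y=\partial\widehat R\ \cup\ (E\cap\widehat R)\ \cup
\bigcup_{S\in\mathcal S}\overline S .
\]
This set is compact, since the squares $S$ can accumulate only at points
of $E$. Form $\Gamma_0$ from $Y$ by replacing each $\overline S$ with a
square grid that contains $\partial S$ and has mesh between
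$\eta\ell(S)/2$ and $\eta\ell(S)$. The set $\Gamma_0$ is compact as well.
By~\eqref{eq:low} we have
$\HH(E\cap\widehat R)\lesssim\sigma(B(c_R,10\ell(R)))\lesssim\ell(R)$.
Lemma~\ref{lem:pack} then gives $\HH(\Gamma_0)\lesssim\ell(R)/\eta$.

Let $Q$ and $z$ be as in the statement, so that $z\in\widehat R$. If $z$
lies in no square of $\mathcal S$, then $z\in\Gamma_0$. Suppose that
$z\in S\in\mathcal S$. If $\ell(S)\ge2\ell(Q)$, then
$|c_Q-c_S|\le5\ell(S)$, and~\eqref{eq:mono} would put $S$ in
$\TT(\delta)$. So $\ell(S)\le\ell(Q)$. In either case
$\dist(z,\Gamma_0)\le\eta\ell(Q)$.

It remains to connect $\Gamma_0$. For $r=2^{-j}\ell(R)$ with $j\ge0$, call
two points of $Y$ equivalent if they are joined by a finite chain in $Y$
with steps shorter than $r$. We call the classes $r$-components, and let
$n(r)$ be their number. Each of them is compact.

An $r$-component $X$ that does not contain $\partial\widehat R$ meets $E$
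and is at distance at least $r$ from $\partial\widehat R$. Choose
$z\in X\cap E$ with the largest $x$-coordinate. Every point of $E$ at
distance less than $r$ from $z$ lies in $X$. Thus the dyadic square of
side $r$ containing $z$ is an end. This square either belongs to
$\TT(\delta)$ or lies in some $S\in\mathcal S$ with $\ell(S)\ge r$.

A square of side $r$ meets a bounded number of $r$-components, and each
$S$ lies in a single one. Consequently
\[
n(r)\lesssim1+\#\{\text{ends }Q\in\TT(\delta):Q\subset\widehat R,\
\ell(Q)=r\}+\#\{S\in\mathcal S:\ell(S)\ge r\}.
\]
We apply the definition of $N(\delta)$ to those of the $49$ squares of
$\widehat R$ that belong to $\TT(\delta)$, and use Lemma~\ref{lem:pack}.
This gives
\[
\sum_rr\,n(r)\lesssim(N(\delta)+1)\ell(R).
\]

Inside the $r$-components, the $(r/2)$-components can be joined by a total
of at most $n(r/2)$ segments, each shorter than $r$ and with endpoints in
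$Y$. The $\ell(R)$-components can be joined by $O(1)$ segments of length
$O(\ell(R))$. An endpoint interior to some $S$ can be moved along its
segment to $\partial S$. So we may assume that all the endpoints lie in
$\Gamma_0$.

Let $\Gamma$ be the union of $\Gamma_0$ and these segments. It is
compact. Any two of its points are joined by chains in $\Gamma$ with
arbitrarily short steps, because a chain through a square $S$ can be
redirected along its grid. Hence $\Gamma$ is connected, and
$\HH(\Gamma)\lesssim(N(\delta)+1/\eta)\ell(R)$.\qed

\end{document}
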